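\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremLetter}{Theorem}
\renewcommand{\thetheoremLetter}{\Alph{theoremLetter}}
\newtheorem{corollaryLetter}[theoremLetter]{Corollary}

\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
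\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\gsr}{\mathfrak g^{\mathrm{sr}}}
\newcommand{\KKK}{\mathrm{K3}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bw}[1]{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Hyperk\"ahler fourfolds of square $4$ and the Lie algebra $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct explicitly the general polarized hyperk\"ahler fourfold of $\KKK^{[2]}$-type with square $4$. It compactifies the locus of subregular semisimple elements in a $7$-dimensional affine subspace of the Lie algebra $\mathfrak e_7$. Its Coble type quartic in $\bP^9$ is obtained by restricting the versal deformation of the $E_7$ singularity to this subspace. As a consequence, the $20$-dimensional moduli space of these fourfolds is unirational, and so are infinitely many moduli spaces of hyperk\"ahler manifolds of higher dimension.
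\end{abstract}

\maketitle

\section{Introduction}

A general polarized K3 surface of degree $2$ is a double plane, and a general one of degree $4$ is a quartic surface. For hyperk\"ahler fourfolds of $\KKK^{[2]}$-type, the counterpart of the first statement is O'Grady's description of the general fourfold of square $2$ as a double EPW sextic \cite{OG}. In this paper we give the counterpart of the second.

Let $\cM_{2d}^{(\gamma)}$ be the moduli space of polarized fourfolds $(X,H)$ of $\KKK^{[2]}$-type in which $H$ has Beauville--Bogomolov--Fujiki square $2d$ and divisibility $\gamma$. In square $4$ the divisibility is always $1$, and $\cM_4^{(1)}$ is irreducible of dimension $20$. R\'ios Ortiz, Rojas, and Song showed that its general member is embedded by $|H|$ in $\bP^9$ \cite{RRS}. Together with Piroddi, they then proved that $X$ is the singular scheme of a unique quartic hypersurface, its \emph{Coble type quartic} \cite[Theorem~A]{PRRS}. Their proof does not produce an equation. They ask for an explicit unirational parametrization of these quartics \cite[Problem~D]{PRRS}, and also whether the quartics have a Lie-theoretic origin, as the classical Coble hypersurfaces do \cite{GSW}. We answer both questions.

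Let $V_8$ be a vector space of dimension $8$ and let $V_7\subset V_8$ be a hyperplane. Consider the complex simple Lie algebra of type $E_7$ and its $7$-dimensional subspace
\[
\fg=\fsl(V_8)\oplus\bw4V_8^\vee,\qquad \fa\coloneqq\Hom(V_8/V_7,V_7)\subset\fsl(V_8).
\]
We write $\gsr\subset\fg$ for the set of \emph{subregular semisimple} elements, that is, semisimple elements whose centralizer has dimension $9$. It has codimension $3$ in $\fg$.

To a polynomial $c=t^8+c_2t^6+c_3t^5+\dots+c_8$ and a point $(x,y)\in\bC^2$ we attach the matrix
\begin{equation}\label{eq:M}
M(x,y,c)\coloneqq\frac12\begin{pmatrix}
2c_8&c_7&c_6-y&\frac13c_4-x\\
c_7&2y&c_5&c_3\\
c_6-y&c_5&2x+\frac43c_4&c_2\\
\frac13c_4-x&c_3&c_2&2
\end{pmatrix}.
\end{equation}
We will see that there are unique invariant polynomials $p_d$ of degree $d$ on $\fg$ such that
\begin{equation}\label{eq:P}
P(x,y,\cdot)\coloneqq x^3y+y^3+p_2\,xy^2+p_6\,y^2+p_8\,xy+p_{10}\,x^2+p_{12}\,y+p_{14}\,x+p_{18}
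\end{equation}
takes the value $-4\det M(x,y,c)$ at every element of $\fsl(V_8)$ with characteristic polynomial $c$. The right hand side of \eqref{eq:P} is a normal form for the versal deformation of the $E_7$ curve singularity. For $h\in\fg$ we set
\begin{equation}\label{eq:F}
F_h(x,y,z,\xi)\coloneqq z^4\,P\Big(\frac xz,\frac yz,\,h+\frac\xi z\Big),\qquad (x,y,z,\xi)\in\bC^3\oplus\fa.
\end{equation}
Although $p_{18}$ has degree $18$, this turns out to be a polynomial, homogeneous of degree $4$. Let $Y_h\subset\bP^9=\bP(\bC^3\oplus\fa)$ be the quartic that it defines, and let $X_h\coloneqq\Sing(Y_h)$ be the scheme cut out by its ten partial derivatives. Our main results are the following.

\begin{theoremLetter}\label{thm:A}
For a general $h\in\fg$, the scheme $X_h$ is a smooth hyperk\"ahler fourfold of $\KKK^{[2]}$-type, and its hyperplane class has square $4$. It has a dense open subset isomorphic to
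\[
(h+\fa)\cap\gsr.
\]
Conversely, a general $(X,H)\in\cM_4^{(1)}$ is isomorphic to $(X_h,\cO(1))$ for some $h\in\fg$, and $Y_h$ is its Coble type quartic.
\end{theoremLetter}

\begin{theoremLetter}\label{thm:B}
The moduli space $\cM_4^{(1)}$ is unirational. The same holds for the variety $\Sigma\subset|\cO_{\bP^9}(4)|$ of Coble type quartics, for its GIT quotient $\cM_{\mathrm{Coble}4}$, and for the moduli space of triples $(X,H,p)$ with $(X,H)\in\cM_4^{(1)}$ and $p\in X$. Moreover, the fourfolds defined over $\bQ$ are Zariski dense in $\cM_4^{(1)}$.
\end{theoremLetter}

The Torelli theorem carries the unirationality over to higher dimensions.

\begin{corollaryLetter}\label{cor:C}
Let $m=k^2+2l^2$ with $k,l$ coprime integers. The moduli space of polarized manifolds of $\KKK^{[m+1]}$-type with
\[
(q(H),\dv(H))=\begin{cases}(4m,m)&\text{if $m$ is odd,}\\(m,m/2)&\text{if $m$ is even}\end{cases}
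\]
has a unirational component of dimension $20$. In particular, this applies to sixfolds of $\KKK^{[3]}$-type with square $2$.
\end{corollaryLetter}

\bigskip

Let us compare these results with earlier work. For $\KKK^{[2]}$-type, the classical locally complete families are those of Beauville--Donagi \cite{BD}, O'Grady \cite{OG}, Debarre--Voisin \cite{DV}, and Iliev--Ranestad \cite{IR}. Their primitive lattices have discriminants $3$, $4$, $11$, and $19$. The families of $\KKK^{[n]}$-type in \cite{LLSvS,BLMNPS} and \cite{IKKR,PPZ} share the periods of the first and the second of these, respectively. In square $4$ the discriminant is $8$, so our family cannot be reached from any of them by a rational Hodge isometry. For Kummer type, locally complete families have recently been constructed in \cite{GRS,FF}. In the opposite direction, $\cM_{2d}^{(1)}$ is of general type for $d\ge12$ \cite{GHS}.

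Several of our ingredients are known. Plane quartics whose coefficients are invariants of the Weyl group of $E_7$ go back to Bramble \cite{Bramble} (see also \cite{KatzM,Thorne}). Their relation with subregular elements is the subject of Brieskorn--Slodowy theory \cite{Brieskorn,Slodowy}. The determinant of \eqref{eq:M} is the Hessian quartic of a Cayley octad, and we prove its invariance using the classical Cremona action on octads \cite{Coble,DO}. Panyushev, Premet, and Yakimova \cite{PPY} showed that $\mathfrak e_7$ has basic invariants of the small degrees along a root vector that we need. We give direct proofs of the facts we use for the normal form \eqref{eq:P}. Finally, our way of computing a limit of singular loci from syzygies among the polars is taken from \cite{PRRS}, where the degeneration to the symmetric determinant is also described \cite[Section~5.3]{PRRS}. What is new is the family \eqref{eq:F} and its identification with the Coble type quartics. No computer calculation is used.

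\subsection*{Structure of the paper}
In Section~\ref{sec:quartics} we construct the invariants $p_d$ and show that $F_h$ is a quartic. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:A}, which has three steps.

\textbf{Step 1.} Subregular elements give singular points of $Y_h$, so that $\dim X_h\ge4$ for all $h$ (Proposition~\ref{prop:lower}).

\textbf{Step 2.} For a Jordan block $N\in\fsl(V_8)$, the quartic $Y_N$ is the symmetric determinant. Each $\omega\in\bw4V_8^\vee$ determines a quartic form on $\bP^3$, and all quartic forms occur. If the form defines a smooth surface $S$, then $X_{N+\eps\omega}$ tends to $\Sym^2S$ as $\eps\to0$ (Proposition~\ref{prop:limit}).

\textbf{Step 3.} A theorem of Namikawa allows us to identify $X_{N+\eps\omega}$ with a deformation of $S^{[2]}$. The periods of our family then accumulate along a whole divisor lying outside $\cM_4^{(1)}$, which forces the family to have $20$ moduli.

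Theorem~\ref{thm:B} and Corollary~\ref{cor:C} are deduced in Section~\ref{sec:moduli}. We end with some questions in Section~\ref{sec:spec}.

\section{Quartic hypersurfaces from $E_7$}\label{sec:quartics}

We take for $V_8$ and $V_7$ the spaces of polynomials in $t$ of degree at most $7$ and $6$. Let $G$ be the adjoint group of $\fg$, and let
\[
\ft=\{a=(a_1,\dots,a_8)\mid a_1+\dots+a_8=0\}\subset\fsl(V_8)
\]
be the space of diagonal matrices in the basis $1,t,\dots,t^7$. It is a Cartan subalgebra of $\fg$. The roots are the $56$ forms $a_i-a_j$, whose root spaces lie in $\fsl(V_8)$, and the $70$ sums of four distinct $a_i$, whose root spaces span $\bw4V_8^\vee$. The subspace $\fa$ is the sum of the root spaces of the $a_i-a_8$. We set
\[
\alpha\coloneqq a_1+a_2+a_3+a_4,\qquad\alpha^\vee=\tfrac12(1,1,1,1,-1,-1,-1,-1).
\]
The Weyl group $W$ acts transitively on the roots. It is generated by the permutations of the $a_i$ and the reflection $s_\alpha$.

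\subsection{A determinantal formula for the invariants}
Let $B\coloneqq\langle1,t,t^2,t^4\rangle\subset\bC[t]$. A monic quartic polynomial lies in $B$ if and only if its roots add up to zero. We identify $\Sym^2B$ with the space of symmetric matrices by means of this basis. We write $g_1\cdot g_2\in\Sym^2B$ for the symmetric product, and $g_1g_2\in\bC[t]$ for the ordinary one. The multiplication map
\[
\mu\colon\Sym^2B\longrightarrow\langle1,t,\dots,t^6,t^8\rangle
\]
is surjective with $2$-dimensional kernel. The matrix \eqref{eq:M} satisfies $\mu(M(x,y,c))=c$, so $(x,y)$ are affine coordinates on the plane $\mu^{-1}(c)$. For $a\in\ft$ we define
\[
P(x,y,a)\coloneqq-4\det M(x,y,c),\qquad c=\prod_{i=1}^8(t-a_i).
\]

\begin{lemma}\label{lem:shape}
The polynomial $P$ has the form \eqref{eq:P}, where $p_d$ is homogeneous of degree $d$ on $\ft$. As a polynomial in $c_2,\dots,c_8$, the coefficient $p_d$ has degree at most $m_d$, where
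\[
(m_2,m_6,m_8,m_{10},m_{12},m_{14},m_{18})\coloneqq(1,2,2,2,3,3,4).
\]
\end{lemma}
\begin{proof}
Give $x,y,c_k$ the weights $4,6,k$. Then $\det M$ is weighted homogeneous of weight $18$, and its ordinary degree is at most $4$. Hence the coefficient of $x^iy^j$ has weight $18-4i-6j$, and degree at most $4-i-j$ in the $c_k$. In particular $x^4$ does not occur, the coefficients of $x^3y$ and $y^3$ are constants, and those of $x^3$ and $x^2y$ are constant multiples of $c_6$ and $c_4$. To find these four constants, we set to zero all $c_k$ other than $c_4$ and $c_6$. This gives
\[
P=y(y-c_6)^2+y\big(x+\tfrac23c_4\big)\big(x-\tfrac13c_4\big)^2,
\]
so the constants are $1,1,0,0$. The remaining monomials of weight at most $18$ are those multiplying the $p_d$ in \eqref{eq:P}.
\end{proof}

\begin{proposition}\label{prop:invariance}
The polynomials $p_d$ are invariant under $W$.
\end{proposition}
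\begin{proof}
Only the reflection $s_\alpha$ needs to be considered. Let $a\in\ft$ be general, and put $\sigma\coloneqq\alpha(a)$ and $a'\coloneqq s_\alpha(a)$. Thus $a_i'=a_i-\sigma/2$ for $i\le4$, and $a_i'=a_i+\sigma/2$ for $i\ge5$. Set
\[
\phi\coloneqq\prod_{i=1}^4(t-a_i),\qquad w_i\coloneqq\frac{t-a_i+\sigma}{t-a_i},\qquad b_i\coloneqq\phi\, w_i\qquad(1\le i\le4).
\]
We denote the corresponding objects for $a'$ by a prime; note that $\sigma'=-\sigma$.

The roots of $b_i$ add up to zero, so $b_i\in B$. For $i,j\le4$ we have $b_i(a_j)=0$ if $j\ne i$, and $b_i(a_i)=\sigma\prod_{j\ne i}(a_i-a_j)$. Let $\vartheta$ be the Vandermonde determinant of $a_1,\dots,a_4$. The map $B\to\bC^4$ of evaluation at these four points has determinant $\pm\sigma\vartheta$. Hence $(b_i)$ is a basis of $B$, with determinant $\pm\sigma^3\vartheta$ relative to the monomial basis. The basis $(b_i')$ has the same determinant up to sign.

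Since $c$ vanishes at $a_1,\dots,a_4$, every element of $\mu^{-1}(c)$ has the form $M=\sum_{i<j}m_{ij}\,b_i\cdot b_j$. Define
\[
\psi(M)\coloneqq\sum_{i<j}m_{ij}\,b_k'\cdot b_l',\qquad\text{where }\{i,j,k,l\}=\{1,2,3,4\}.
\]
The determinant of a symmetric $4\times4$ matrix $(m_{ij})$ with zero diagonal depends only on the three products $m_{12}m_{34}$, $m_{13}m_{24}$, and $m_{14}m_{23}$. Therefore $\det\psi(M)=\det M$. Furthermore, with $t'\coloneqq t+\sigma/2$ we have
\[
w_i'(t')=w_i(t)^{-1},\qquad\phi'(t')=(\phi\,w_1w_2w_3w_4)(t),
\]
and so
\[
\frac{b_k'b_l'}{\phi'}(t')=\frac{b_ib_j}{\phi}(t).
\]
We also have $(c'/\phi')(t')=(c/\phi)(t)$, and it follows that $\mu(\psi(M))=c'$.

Thus $\psi$ is an affine isomorphism $\mu^{-1}(c)\to\mu^{-1}(c')$, and in coordinates $P(\psi(x,y),a')=P(x,y,a)$. The quartic part of $P$ is $x^3y$, which forces $\psi(x,y)=(\lambda x+x_0,\lambda^{-3}y+y_0)$ for some $\lambda,x_0,y_0$. Comparing the coefficients of $x^3$, $x^2y$, and $y^3$, we get $y_0=0$, $x_0=0$, and $\lambda^9=1$. Hence $(p_d\circ s_\alpha)^9=p_d^9$ on $\ft$, so $p_d\circ s_\alpha=\zeta p_d$ for a ninth root of unity $\zeta$. Since $s_\alpha$ is an involution, this implies $p_d\circ s_\alpha=p_d$.
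\end{proof}

By Chevalley's restriction theorem, each $p_d$ extends uniquely to a $G$-invariant polynomial on $\fg$. This defines $P$ on $\bC^2\times\fg$. By invariance under $\SL(V_8)$, we have
\begin{equation}\label{eq:sl8}
P(x,y,A)=-4\det M\big(x,y,\det(t-A)\big)\qquad\text{for all }A\in\fsl(V_8).
\end{equation}

\subsection{Degree along a root vector}
The numbers $d-m_d$ are $1,4,6,8,9,11,14$. They are the degrees found for the minimal nilpotent orbit of $E_7$ in \cite[Table~1]{PPY}, and the next proposition is a version of that result for our choice of invariants.

\begin{proposition}\label{prop:degree}
For every $h\in\fg$, the polynomial $\xi\mapsto p_d(h+\xi)$ on $\fa$ has degree at most $m_d$. Consequently $F_h$ is a quartic form, whose coefficients are polynomials in $h$.
\end{proposition}
\begin{proof}
Write $p=p_d$ and $m=m_d$. Every nonzero element of $\fa$ is a nilpotent matrix of rank one, and so is conjugate to a root vector $e$ for $\beta\coloneqq a_1-a_2$. It is therefore enough to show that $p(h+ue)$ has degree at most $m$ in $u$ for every $h\in\fg$. Complete $e$ to an $\fsl_2$-triple $(e,\beta^\vee,e_-)$, and let $\fg=\bigoplus_{i=-2}^2\fg(i)$ be the grading by $\ad\beta^\vee$. We have $\fg(2)=\bC e$ and $\fg(-2)=\bC e_-$.

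We first claim that $p$ vanishes to order at least $d-2m$ at $\beta^\vee=(1,-1,0,\dots,0)$. For $a\in\ft$, each $c_k(a+u\beta^\vee)$ has degree at most $2$ in $u$, so $p(a+u\beta^\vee)$ has degree at most $2m$ by Lemma~\ref{lem:shape}. By homogeneity, $p(\beta^\vee+ua)$ is divisible by $u^{d-2m}$. Now the homogeneous components of the function $b\mapsto p(\beta^\vee+b)$ on the reductive Lie algebra $\fg(0)$ are invariant polynomials. Those of degree less than $d-2m$ vanish on $\ft$, hence on $\fg(0)$. The claim follows, because $p$ is invariant and the action map $G\times\fg(0)\to\fg$ is a submersion at $(1,\beta^\vee)$.

By continuity, we may assume that $h=\sum h_i$ has $h_{-2}=\lambda e_-$ with $\lambda\ne0$. The map $\ad e_-\colon\fg(1)\to\fg(-1)$ is bijective, and $\exp(\ad n)$ fixes $e$ for $n\in\fg(1)$. After conjugation we may thus assume that $h_{-1}=0$. Acting by the element of $G$ which multiplies $\fg(i)$ by $r^{-i}$, we find
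\[
p(h+r^4e)=r^{2d}\,p\big(e+\lambda e_-+r^{-2}h_0+r^{-3}h_1+r^{-4}h_2\big).
\]
The element $e+\lambda e_-$ is conjugate to a nonzero multiple of $\beta^\vee$. By the claim, the right hand side is $O(r^{2d-2(d-2m)})=O(r^{4m})$ as $r\to\infty$. This proves the bound.

Finally, $p_d$ multiplies a monomial of degree $4-m_d$ in \eqref{eq:P}. Hence $P(x,y,h+\xi)$ has degree $4$ in $(x,y,\xi)$, and $F_h$ is its homogenization.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proof}

Let $R\subset\bP(\Sym^2B)$ be the variety of tensors of rank at most $2$. We will use two classical facts, which are the fundamental theorems of invariant theory for $\mathrm O(2)$. First, the map $(g_1,g_2)\mapsto g_1\cdot g_2$ identifies $R$ with $\Sym^2\bP(B)$. Second, the ideal of $R$ is generated by the $3\times3$ minors, so that $R$ is the singular scheme of the determinant.

\subsection{Subregular elements}
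Let $\ft_\alpha^\circ\subset\ker\alpha$ be the open subset where no root other than $\pm\alpha$ vanishes. Then $\gsr=G\cdot\ft_\alpha^\circ$. The centralizer of $A\in\gsr$ is the sum of its $6$-dimensional center $\fz_A$ and a subalgebra $\fs_A\cong\fsl_2$. The $\fs_A$ are exactly the conjugates of the $\fsl_2$-subalgebra attached to a root. The decomposition
\[
\fg=[\fg,A]\oplus\fz_A\oplus\fs_A
\]
is orthogonal for the Killing form. The set $\gsr$ is a smooth irreducible locally closed subvariety of dimension $130$, with tangent space $[\fg,A]\oplus\fz_A=\fs_A^\perp$ at $A$.

\begin{lemma}\label{lem:node}
For each $A\in\gsr$, there is exactly one $(x,y)\in\bC^2$ such that $P$ and its differential on $\bC^2\times\fg$ vanish at $(x,y,A)$. For $A=a\in\ft_\alpha^\circ$, it is given by
\[
M(x,y,c)=g_1\cdot g_2,\qquad g_1=\prod_{i\le4}(t-a_i),\quad g_2=\prod_{i\ge5}(t-a_i).
\]
\end{lemma}
\begin{proof}
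We may assume that $A=a\in\ft_\alpha^\circ$. The differential at $a$ of an invariant function is fixed by the maximal torus, so it vanishes on all root spaces. We may thus restrict $P$ to $\bC^2\times\ft$. Since the $a_i$ are distinct, the map $(x,y,a)\mapsto M(x,y,c)$ to the affine chart $M_{44}=1$ of $\bP(\Sym^2B)$ is \'etale at our point. The condition therefore says that $M(x,y,c)=g_1\cdot g_2$ for some monic quartics $g_1,g_2\in B$. Such tensors correspond to the factorizations $c=g_1g_2$ in which the roots of each factor add up to zero. By the definition of $\ft_\alpha^\circ$, there is exactly one such factorization up to order.
\end{proof}

\begin{lemma}\label{lem:transverse}
There exists $A\in\gsr$ such that $\fa+\fs_A^\perp=\fg$.
\end{lemma}
\begin{proof}
The roots $a_5-a_6$, $a_6-a_7$, $a_7-a_8$, and $a_1+a_2+a_7+a_8$ are the simple roots of a subalgebra $\mathfrak{so}_8=\bw2\bC^8$ of $\fg$. In a suitable hyperbolic basis $e_{\pm1},\dots,e_{\pm4}$ of $\bC^8$, the root spaces of $a_5-a_8$, $a_6-a_8$, and $a_7-a_8$ are spanned by $e_1\wedge e_{-4}$, $e_2\wedge e_{-4}$, and $e_3\wedge e_{-4}$. So $\fa$ contains $e_{-4}\wedge I$, where $I\coloneqq\langle e_1,e_2,e_3,e_{-4}\rangle$.

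Let $E\subset\bC^8$ be a general subspace of dimension $4$. It is nondegenerate, the orthogonal projection $I\to E$ is bijective, and the image $v_0$ of $e_{-4}$ is not isotropic. The orthogonal projection $\bw2\bC^8\to\bw2E$ maps $e_{-4}\wedge I$ onto $v_0\wedge E$. Write $\bw2E=\fs_+\oplus\fs_-$ as a sum of two copies of $\fsl_2$. If we rescale $v_0$ and complete it to an orthonormal basis of $E$, then $\fs_\pm$ has the basis $v_0\wedge v_i\pm v_j\wedge v_k$, where $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$. Hence $v_0\wedge E$ projects onto $\fs_+$.

The Killing form of $\fg$ restricts to a nonzero multiple of the natural form on $\bw2\bC^8$, so we have shown that $\fa+\fs_+^\perp=\fg$. Since $E$ is conjugate to $\langle e_{\pm1},e_{\pm2}\rangle$ under $\mathrm{SO}(8)$, the subalgebra $\fs_+$ is conjugate to the one attached to a root.
\end{proof}

Let $\cS\subset\bC^2\times\gsr$ be the closed subvariety formed by the points of Lemma~\ref{lem:node}. It is the image of $G\times\ft_\alpha^\circ$, hence irreducible. It maps bijectively onto the smooth variety $\gsr$, so $\cS\cong\gsr$ by Zariski's main theorem. Let $\cX\subset\bP^9\times\fg$ be the scheme defined by the partial derivatives of $F_h$ with respect to the coordinates of $\bP^9$. Its fiber over $h$ is $X_h$. We have an immersion
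\begin{equation}\label{eq:immersion}
\cS\times\fa\longrightarrow\cX,\qquad\big((x,y,A),\xi\big)\longmapsto\big((x:y:1:\xi),\,A-\xi\big),
\end{equation}
and we denote by $\cX'$ the closure of its image.

\begin{proposition}\label{prop:lower}
The variety $\cX'$ is irreducible of dimension $137$, and it maps onto $\fg$. In particular, $\dim X_h\ge\dim\cX'_h\ge4$ for every $h\in\fg$.
\end{proposition}
\begin{proof}
The map $\gsr\times\fa\to\fg$ sending $(A,\xi)$ to $A-\xi$ is dominant by Lemma~\ref{lem:transverse}. It remains to note that $\cX'\to\fg$ is proper and that $\dim\fg=133$.
\end{proof}

\subsection{Perturbing the symmetric determinant}
Let $N\in\fsl(V_8)$ be the multiplication by $t$ modulo $t^8$. For $\xi\in\fa$, the endomorphism $N+\xi$ is the multiplication by $t$ modulo $c\coloneqq t^8-\xi(t^7)$, and its characteristic polynomial is $c$. Thus $c_2,\dots,c_8$ are linear coordinates on $\fa$. Replacing the entry $M_{44}=1$ of \eqref{eq:M} by $z$ gives a linear isomorphism $\bC^3\oplus\fa\cong\Sym^2B$, which we use as an identification from now on. By \eqref{eq:sl8},
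\[
F_N=-4\det,\qquad X_N=R.
\]
If $\zeta^4=-1$, the scalar matrix $\zeta\in\SL(V_8)$ acts trivially on $\fsl(V_8)$ and by $-1$ on $\bw4V_8^\vee$. For $\omega\in\bw4V_8^\vee$, the form $F_{N+\eps\omega}$ is therefore even in $\eps$, and we can write
\begin{equation}\label{eq:expansion}
F_{N+\eps\omega}=-4\det+\,\eps^2Q_\omega+O(\eps^4).
\end{equation}
We will compute the restriction of $Q_\omega$ to $R$ in terms of the quartic form
\[
f_\omega(g)\coloneqq\omega(g,\,tg,\,t^2g,\,t^3g),\qquad g\in B.
\]

\begin{lemma}\label{lem:all-quartics}
The linear map $\bw4V_8^\vee\to\Sym^4B^\vee$ sending $\omega$ to $f_\omega$ is surjective.
\end{lemma}
\begin{proof}
Write $g=\sum_{k=0}^4u_kt^k$, and set $u_k=0$ for all other $k$. The image is spanned by the restrictions to $u_3=0$ of the maximal minors of the matrix $(u_{j-i})_{0\le i\le3,\,0\le j\le7}$. It is well known that these minors form a basis of the quartic forms in $u_0,\dots,u_4$. Indeed, give $u_k$ the weight $k^2$. In the minor with columns $j_0<\dots<j_3$, the diagonal term $\prod_iu_{j_i-i}$ is the unique term of lowest weight, and every monomial of degree $4$ is the diagonal term of exactly one minor.
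\end{proof}

The following computation is the heart of the proof.

\begin{proposition}\label{prop:second-order}
There is a constant $\kappa\ne0$ such that
\[
Q_\omega(g_1\cdot g_2)=\kappa\,f_\omega(g_1)\,f_\omega(g_2)
\]
for all $\omega\in\bw4V_8^\vee$ and all $g_1,g_2\in B$.
\end{proposition}
\begin{proof}
Let $g_1,g_2\in B$ be general monic quartics, and let $(x,y,1,\xi)$ be the vector corresponding to $g_1\cdot g_2$. The endomorphism $A\coloneqq N+\xi$ is the multiplication by $t$ on $\bC[t]/(g_1g_2)$. In this proof we take roots and root spaces with respect to an eigenbasis of $A$, listing the zeros of $g_1$ first. Then $A\in\ft_\alpha^\circ$.

By Lemma~\ref{lem:node}, the invariant function $P(x,y,\cdot)$ on $\fg$ vanishes at $A$ together with its differential. Let $\Phi$ be the quadratic term of its Taylor expansion at $A$, so that
\[
Q_\omega(g_1\cdot g_2)=\Phi(\omega).
\]
The differential vanishes along the whole orbit of $A$, hence $[\fg,A]$ lies in the kernel of $\Phi$. Moreover $\Phi$ is invariant under the centralizer of $A$. So there is a scalar $\rho$ with $\Phi(v)=\rho K(v,v)$ for all $v\in\fs_A$, where $K$ is the Killing form.

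Write $\omega=\sum\omega_\beta$ as a sum of root vectors. The terms with $\beta\ne\pm\alpha$ lie in $[\fg,A]$, and therefore
\[
\Phi(\omega)=2\rho\,K(\omega_\alpha,\omega_{-\alpha}).
\]
The subspace $\langle g_1,tg_1,t^2g_1,t^3g_1\rangle$ is the sum of the eigenspaces of $A$ for the zeros of $g_2$, and the same holds with $g_1$ and $g_2$ exchanged. So $f_\omega(g_1)$ and $f_\omega(g_2)$ are the coordinates of $\omega_\alpha$ and $\omega_{-\alpha}$ with respect to suitable bases of the two root spaces. We obtain
\[
Q_\omega(g_1\cdot g_2)=\kappa(g_1,g_2)\,f_\omega(g_1)\,f_\omega(g_2),
\]
where $\kappa(g_1,g_2)$ does not depend on $\omega$, and vanishes only if $\rho$ does.

It follows that the quotient $Q_\omega(g_1\cdot g_2)/\big(f_\omega(g_1)f_\omega(g_2)\big)$ of two forms of bidegree $(4,4)$ is the same rational function on $\bP(B)\times\bP(B)$ for all $\omega$ with $f_\omega\neq0$. By Lemma~\ref{lem:all-quartics}, we can choose $\omega$ so that the denominator does not vanish at any given point. This function is thus regular, hence a constant $\kappa$.

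It remains to see that $\rho\ne0$ for general $g_1,g_2$. The number $\Phi(2\alpha^\vee)$ is the coefficient of $r^2$ in
\[
-4\det M\big(x,y,\,g_1(t-r)\,g_2(t+r)\big).
\]
This coefficient is a polynomial function of the pair of monic quartics $g_1,g_2\in B$, so it suffices to find one pair at which it is nonzero. For $g_1=t^4$ and $g_2=t^4+1$, we have $(x,y)=(-\frac23,0)$ and $g_1(t-r)g_2(t+r)=t^8+t^4-4rt^3+O(r^2)$. Then
\[
M=\begin{pmatrix}0&0&0&\frac12\\0&0&-2r&0\\0&-2r&0&0\\\frac12&0&0&1\end{pmatrix}+O(r^2),\qquad\det M=r^2+O(r^3),
\]
which concludes the proof.
\end{proof}

\subsection{The flat limit}
For a quartic form $f$ on $B$, we view $f\otimes f$ as the section of $\cO_R(4)$ with value $f(g_1)f(g_2)$ at $g_1\cdot g_2$.

\begin{lemma}\label{lem:equations}
Assume that $S\coloneqq Z(f)\subset\bP(B)$ is a smooth quartic surface. Then the sections
\[
D(f\otimes f)=Df\otimes f+f\otimes Df,\qquad D\in\fsl(B),
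\]
cut out the reduced subvariety $\Sym^2S\subset R$ scheme-theoretically.
\end{lemma}
\begin{proof}
The sections clearly vanish on $\Sym^2S$. Note that $df$ does not vanish at any nonzero vector of $B$.

Let $p_1,p_2\in B$ be linearly independent. The map $\bP(B)\times\bP(B)\to R$ is \'etale at the corresponding point. As $D$ varies, the pair $(Dp_1,Dp_2)$ takes all values in $B\oplus B$. So there are $D_1,D_2$ for which the matrix $\big((D_if)(p_j)\big)$ is invertible. The two sections $D_i(f\otimes f)$ then generate the ideal $(f\otimes1,1\otimes f)$ near this point, as required.

At a diagonal point $(p,p)$ with $p\notin S$, the value $2f(p)\,(Df)(p)$ is nonzero for some $D$.

Finally, let $p\in S$. Choose coordinates such that $p=(1:0:0:0)$ and $f=w_0^3w_1+\cdots$, where the omitted terms vanish to order at least $2$ at $p$. We work in the chart $w_0=1$. Apply to $f$ the four traceless vector fields
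\[
w_0\partial_1,\qquad w_1\partial_1-w_2\partial_2,\qquad w_2\partial_1,\qquad w_3\partial_1.
\]
Modulo $\fm_p^2$ we obtain a unit and $w_1,w_2,w_3$. Hence the $Df$ span $\cO_p/\fm_p^2$.

Let $\cO$ be the local ring of $\bP(B)\times\bP(B)$ at $(p,p)$, let $\tau$ be the involution exchanging the factors, and let $(\cO^+,\fm^+)$ be the local ring of invariants. The ideal $\fm^+\cO$ is generated by the sums $w_i\otimes1+1\otimes w_i$ and the products of two differences $w_i\otimes1-1\otimes w_i$. So the first projection induces an isomorphism $\cO_p/\fm_p^2\cong\cO/\fm^+\cO$. By Nakayama's lemma, the $Df\otimes1$ generate $\cO$ as an $\cO^+$-module. The ideal of $\Sym^2S$ in $\cO^+$ is the invariant part of $(f\otimes1,1\otimes f)$. It is the image of the $\cO^+$-linear map
\[
\cO\longrightarrow\cO^+,\qquad u\longmapsto u\,(1\otimes f)+\tau(u)\,(f\otimes1),
\]
and this map sends $Df\otimes1$ to $D(f\otimes f)$.
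\end{proof}

\begin{proposition}\label{prop:limit}
Let $\omega\in\bw4V_8^\vee$ be such that $S\coloneqq Z(f_\omega)$ is a smooth quartic surface. Then the flat limit of $X_{N+\eps\omega}$ as $\eps\to0$ is the reduced variety $\Sym^2S\subset\bP^9$.
\end{proposition}
\begin{proof}
Let $\cZ\subset\bP^9\times\mathbf A^1$ be the schematic closure of the family of the $X_{N+\eps\omega}$ over $\eps\ne0$. It is flat over a neighborhood of $0$, and $\dim\cZ_0\ge4$ by Proposition~\ref{prop:lower}.

The partial derivatives of $F_{N+\eps\omega}$ vanish on $\cZ$, so $\cZ_0$ is a closed subscheme of $X_N=R$. An element $D\in\fsl(B)$ acts on $\Sym^2B$ as a linear vector field which annihilates the determinant. By \eqref{eq:expansion},
\[
DF_{N+\eps\omega}=\eps^2\big(DQ_\omega+O(\eps^2)\big).
\]
The left hand side vanishes on $\cZ$, and $\eps$ is not a zero divisor on $\cZ$. Hence $DQ_\omega$ vanishes on $\cZ_0$. Since $R$ is invariant under $\SL(B)$, Proposition~\ref{prop:second-order} shows that $DQ_\omega$ restricts to $\kappa\,D(f_\omega\otimes f_\omega)$ on $R$. By Lemma~\ref{lem:equations}, $\cZ_0$ is a closed subscheme of the integral fourfold $\Sym^2S$. As $\dim\cZ_0\ge4$, they are equal.
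\end{proof}

\subsection{End of proof}
Let $S\subset\bP(B)$ be a smooth quartic surface with hyperplane class $L$. Recall that $H^2(S^{[2]},\bZ)=H^2(S,\bZ)\oplus\bZ\delta$, where $2\delta$ is the exceptional divisor of the Hilbert--Chow morphism. The line bundle $L_2$ induced by $L$ on $S^{[2]}$ has square $4$. Its space of sections is $\Sym^2B^\vee$, and the associated map is the composition $S^{[2]}\to\Sym^2S\subset\bP^9$. We need the following result.

\begin{theorem}[{Namikawa \cite[Theorem~2.2]{Namikawa}; see also \cite[Proposition~11.4]{KM}}]\label{thm:namikawa}
Let $\nu_0\colon\widetilde Z\to Z$ be a symplectic resolution of a projective symplectic variety. Then the Kuranishi spaces $\Def(\widetilde Z)$ and $\Def(Z)$ are smooth, and $\nu_0$ extends to a morphism between the Kuranishi families which covers a finite surjective map $\Def(\widetilde Z)\to\Def(Z)$.
\end{theorem}

\begin{proposition}\label{prop:smooth}
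Let $\omega$ and $S$ be as in Proposition~\ref{prop:limit}. After a finite base change, the pairs $(X_{N+\eps\omega},\cO(1))$ for small $\eps\ne0$ are the fibers of a smooth proper family over a disc whose central fiber is $(S^{[2]},L_2)$. In particular, they are hyperk\"ahler fourfolds of $\KKK^{[2]}$-type with a polarization of square $4$.
\end{proposition}
\begin{proof}
Restrict the flat family $\cZ$ to a small disc $\Delta$. Its fibers are integral and normal, since $\cZ_0=\Sym^2S$ is. By Theorem~\ref{thm:namikawa}, after a finite base change there are a smooth proper family $\widetilde\cZ\to\Delta$ and a morphism $\nu\colon\widetilde\cZ\to\cZ$ over $\Delta$ such that $\nu_0$ is the Hilbert--Chow morphism. We still write $\eps$ for the parameter, and we shrink $\Delta$ when needed. Each $\widetilde\cZ_\eps$ is K\"ahler, and each $\nu_\eps$ is bimeromorphic with fibers of dimension at most $1$. By normality, it suffices to show that $\nu_\eps$ contracts no curve for small $\eps\ne0$.

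Every fiber of $\nu_0$ is a point or a smooth rational curve, and so has a neighborhood in $\widetilde\cZ$ which deformation retracts onto it. By properness, for small $\eps$ each fiber of $\nu_\eps$ lies in one of these neighborhoods. Suppose that $\nu_\eps$ contracts a curve for some small $\eps\neq0$. The class of this curve in
\[
H_2(\widetilde\cZ_\eps,\bZ)=H_2(\widetilde\cZ,\bZ)=H_2(S^{[2]},\bZ)
\]
is then a multiple of the class of an exceptional curve of $\nu_0$, and it is nonzero because $\widetilde\cZ_\eps$ is K\"ahler. The exceptional class is dual to a multiple of $\delta$, so $\delta$ is of type $(1,1)$ on $\widetilde\cZ_\eps$.

By the local Torelli theorem, the locus of $\Def(S^{[2]})$ where $\delta$ remains of type $(1,1)$ is the image of $\Def(S)$ \cite{Beauville}. Hence $(\widetilde\cZ_\eps,\nu_\eps^*\cO(1))\cong(S'^{[2]},L'_2)$ for a small deformation $(S',L')$ of $(S,L)$, which is again a smooth quartic surface. The ten coordinates of $\bP^9$ remain linearly independent on $\widetilde\cZ_\eps$, so they form a basis of $H^0(L'_2)$. Therefore $\cZ_\eps$ is projectively equivalent to $\Sym^2S'\subset R$.

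A form of bidegree $(3,3)$ on $\bP^3\times\bP^3$ which vanishes on $S'\times S'$ is zero. Thus every cubic containing $\Sym^2S'$ contains the sixfold $R$ (compare \cite[Section~5.3]{PRRS}). This is a contradiction, because $\cZ_\eps$ is the singular scheme of a quartic and so is cut out by cubics.
\end{proof}

Let $\cP_4^{(1)}$ be the period space, an irreducible quasiprojective variety of dimension $20$. By the global Torelli theorem \cite[Theorem~1.10]{Markman}, the period map identifies $\cM_4^{(1)}$ with a Zariski open subset of $\cP_4^{(1)}$. The periods of the pairs $(S^{[2]},L_2)$, for $S$ a smooth quartic surface, are dense in the Heegner divisor $\cD_4\subset\cP_4^{(1)}$. This divisor is disjoint from $\cM_4^{(1)}$, since an ample class cannot be orthogonal to a $(1,1)$-class of square $-2$ (see \cite[Theorem~6.1]{DM} and \cite[Section~5.1]{PRRS}).

\begin{proof}[Proof of Theorem~\ref{thm:A}]
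Let $\fg^\circ\subset\fg$ be the set of those $h$ for which the scheme $X_h$ is smooth and irreducible of dimension $4$. It is nonempty by Lemma~\ref{lem:all-quartics} and Proposition~\ref{prop:smooth}.

Let $h\in\fg^\circ$. By Proposition~\ref{prop:lower}, the whole fiber $X_h$ is contained in $\cX'$, so $\cX$ has dimension at least $137$ at each point of $X_h$. The Zariski tangent space of $\cX$ at such a point has dimension at most $4+133$. Hence $\cX$ is smooth there, and the projection $\cX\to\fg$ is a submersion. By properness, $\fg^\circ$ is Zariski open and $\cX\to\fg$ is smooth over it. Since $\fg^\circ$ is connected, Proposition~\ref{prop:smooth} shows that $(X_h,\cO(1))\in\cM_4^{(1)}$ for all $h\in\fg^\circ$. We obtain a morphism
\begin{equation}\label{eq:moduli-map}
\fg^\circ\longrightarrow\cM_4^{(1)}\subset\cP_4^{(1)}.
\end{equation}

Let $T$ be the closure of its image in $\cP_4^{(1)}$; it is irreducible. By Lemma~\ref{lem:all-quartics} and Proposition~\ref{prop:smooth}, $T$ contains the period of $(S^{[2]},L_2)$ for every smooth quartic surface $S$. So $T$ contains the divisor $\cD_4$. It also meets $\cM_4^{(1)}$, which is disjoint from $\cD_4$. Therefore $T=\cP_4^{(1)}$, and \eqref{eq:moduli-map} is dominant.

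For general $h$, the fourfold $X_h$ spans $\bP^9$, as we saw for $X_{N+\eps\omega}$. Since $h^0(X_h,\cO(1))=10$, it is embedded by the complete linear system. Then $Y_h$ is its Coble type quartic, by the uniqueness in \cite[Theorem~A]{PRRS}.

Finally, for general $h$ the variety $(h+\fa)\cap\gsr$ is nonempty and smooth of dimension $4$, by Lemma~\ref{lem:transverse} and generic smoothness. The immersion \eqref{eq:immersion} identifies it with a locally closed subvariety of the irreducible fourfold $X_h$, which must be open and dense.
\end{proof}

\section{Moduli spaces}\label{sec:moduli}

As in \cite[Section~5.2]{PRRS}, let $\Sigma\subset|\cO_{\bP^9}(4)|$ be the closure of the set of Coble type quartics of general members of $\cM_4^{(1)}$, and let $\cM_{\mathrm{Coble}4}\coloneqq\Sigma/\!\!/\SL(10)$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:A}, the vector space $\fg$ dominates $\cM_4^{(1)}$. The rational variety $\SL(10)\times\fg$ dominates $\Sigma$ through $(\gamma,h)\mapsto\gamma(Y_h)$, and so it also dominates $\cM_{\mathrm{Coble}4}$. The total space of the family over $\fg^\circ$ is an open subset of $\cX'$, and it dominates the moduli space of triples. In turn, $\cX'$ is dominated by the rational variety $G\times\ft_\alpha^\circ\times\fa$.

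For the last assertion, note that the $p_d$ have rational coefficients on $\ft$. They are therefore defined over $\bQ$ on the split form $\fg_\bQ$ of $\fg$. So $X_h$ is defined over $\bQ$ whenever $h\in\fg_\bQ$, and $\fg_\bQ\cap\fg^\circ$ is Zariski dense in $\fg$.
\end{proof}

The argument for Corollary~\ref{cor:C} is a standard comparison of period spaces. For $m=2$, this comparison is an instance of the duality observed in \cite{Apostolov}.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
In the lattice $\widetilde\Lambda\coloneqq U^{\oplus4}\oplus E_8(-1)^{\oplus2}$, choose vectors $v_1$ and $v_2$ of squares $2$ and $4$ in two different copies of $U$. Their orthogonal complement is
\[
\Lambda_0\cong U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus\langle-2\rangle\oplus\langle-4\rangle.
\]
The vector $v\coloneqq kv_1+lv_2$ is primitive of square $2m$, so $v^\perp$ is the lattice of $\KKK^{[m+1]}$-type. The lattice $v^\perp\cap\langle v_1,v_2\rangle$ is generated by $\eta=2lv_1-kv_2$ if $k$ is odd, and by $\eta=lv_1-\frac k2v_2$ if $k$ is even. Thus $q(\eta)=4m$ and $q(\eta)=m$, respectively. The orthogonal complement of $\eta$ in $v^\perp$ is $\Lambda_0$, and comparing discriminants gives
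\[
8=\frac{2m\cdot q(\eta)}{\dv(\eta)^2}.
\]
So $\eta$ has the square and the divisibility in the statement.

By the surjectivity of the period map and the projectivity criterion \cite{Huybrechts}, there are polarized manifolds of $\KKK^{[m+1]}$-type whose polarization corresponds to $\eta$. By \cite[Theorem~1.10]{Markman}, a component of their moduli space is birational to the quotient of a connected component of the period domain of $\Lambda_0$ by the group $\Gamma\subset\mathrm O^+(\Lambda_0)$ of monodromy operators fixing $\eta$. An element of $\mathrm O^+(\Lambda_0)$ which acts trivially on the discriminant group extends to $\widetilde\Lambda$ by the identity on $\langle v_1,v_2\rangle$. It then acts trivially on the discriminant group of $v^\perp$, and so belongs to $\Gamma$ by \cite[Lemma~9.2]{Markman}.

The discriminant group of $\Lambda_0$ is $\bZ/2\oplus\bZ/4$, with orthogonal generators of squares $-\frac12$ and $-\frac14$ modulo $2$. Its only isometries are $\pm1$. Hence $\pm\Gamma=\mathrm O^+(\Lambda_0)$, and the quotient does not depend on $(k,l)$. For $(k,l)=(1,0)$ it is $\cP_4^{(1)}$, which is unirational by Theorem~\ref{thm:B}.
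\end{proof}

\section{Speculations}\label{sec:spec}

We close with three questions, none of which is settled here.

First, what are the fibers of \eqref{eq:moduli-map}? The form $F_h$ restricts to $x^3y$ on the line $z=\xi=0$, so $Y_h$ comes with a line having a point of triple contact. Such lines form a family of expected dimension $14$. On the other hand, $Y_h$ does not change, up to projective equivalence, if we rescale $h$, translate it by $\fa$, or conjugate it by the $91$-dimensional stabilizer of $\fa$. This leaves $133-1-7-91=20+14$ parameters. We expect the quotient of $\fg$ by these operations to be birational to the moduli space of pairs formed by a Coble type quartic and such a line.

Second, is $\cM_4^{(1)}$ rational, or at least stably rational?

Third, the relation between $X$ and its Coble type quartic at the level of Hodge structures and derived categories \cite[Problem~E]{PRRS} is not addressed by our results. The affine part of $Y_h$ is the pullback of a family of plane curves over the adjoint quotient of $\fg$, so Springer theory may be a suitable tool for this problem.

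\end{document}
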